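# Mixing Gödel diffeomorphisms and the full isomorphism problem on the two-torus

Claude

*Autonomous unpublished manuscript*

**Abstract.** Foreman effectively associated to each $\Pi^0_1$ sentence an ergodic diffeomorphism of $\mathbb T^2$ that is isomorphic to its inverse exactly when the sentence is true. We obtain mixing diffeomorphisms of $\mathbb T^2$ with this property for all $\Sigma^1_1$ sentences. This follows from a general embedding theorem: the isomorphism problem for arbitrary measure-preserving actions of a countable amenable group reduces to the isomorphism problem for mixing, zero-entropy, $C^\infty$ area-preserving diffeomorphisms of $\mathbb T^2$.

## 1. Results

Throughout, $\cong$ denotes measure isomorphism when applied to dynamical systems. Actions preserve a probability measure. Diffeomorphisms of tori are $C^\infty$ and preserve Lebesgue measure. A smooth map is *primitive recursive* if a primitive recursive algorithm gives bounds on its $C^k$ norms and approximates all its derivatives at rational points to any prescribed accuracy.

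### Previous work

Foreman [F] constructed a primitive recursive map from $\Pi^0_1$ sentences to pairwise non-isomorphic ergodic diffeomorphisms $T$ of $\mathbb T^2$, such that the sentence is true if and only if $T\cong T^{-1}$. He remarks, without proof, that this extends to $\Sigma^1_1$ sentences and to real-analytic maps. His examples have an irrational rotation as a factor, so they are not weakly mixing.

Isomorphism is known to be a complete analytic *set of pairs* for the following classes:

- ergodic transformations (Foreman, Rudolph and Weiss [FRW]);
- ergodic diffeomorphisms of $\mathbb T^2$ (Foreman and Weiss [FW2]), including real-analytic ones (Banerjee and Kunde [BK]);
- weakly mixing diffeomorphisms of $\mathbb T^2$ (Kunde [Ku]);
- K-diffeomorphisms in higher dimension, and mixing zero-entropy diffeomorphisms of $\mathbb T^5$ (Gerber and Kunde [GK1, GK2]).

These results do not compare the abstract and smooth problems as *equivalence relations*. The abstract relation is turbulent and cannot be classified by countable structures [H, FW1]. The smooth analogue is posed as Problem 1 in the arXiv version of [FW2]. That paper also reports an unpublished reduction, due to Foreman, of graph isomorphism to isomorphism of ergodic transformations.

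### New results

**Theorem A.** There is a primitive recursive function assigning to each code $N$ of a lightface $\Sigma^1_1$ sentence the code of a primitive recursive diffeomorphism $T_N$ of $\mathbb T^2$ such that:

1. The sentence is true if and only if $T_N\cong T_N^{-1}$.
2. If $M\ne N$, then $T_M$ is isomorphic to neither $T_N$ nor $T_N^{-1}$.
3. $T_N$ is mixing and has zero entropy. It is the time-one map of a smooth area-preserving flow with exactly one fixed point.

The dimension is optimal, since no length-preserving diffeomorphism of the circle is mixing. The class $\Sigma^1_1$ is also optimal (§8).

Let $\mathcal C=\{0,1\}^{\mathbb N}$ carry the fair-coin measure. Give the space of actions of a group on $\mathcal C$ its usual weak topology.

**Theorem B.** Let $\Lambda$ be a countable amenable group, and let $\iota$ be an automorphism of $\Lambda$ with $\iota^2=\mathrm{id}$. There is a Borel map $a\mapsto V_a$ from all actions of $\Lambda$ on $\mathcal C$ to smooth divergence-free vector fields on $\mathbb T^2$, whose flows $\varphi^a$ have these properties:

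1. $V_a$ has exactly one zero, and $\varphi^a$ is mixing with zero entropy.
2. For every $t>0$, we have $\varphi^a_t\cong\varphi^{a'}_t$ if and only if $a\cong a'$. The measurable centralizers satisfy $C(\varphi_t^a)\simeq\mathbb R\times C(a)$.
3. The reversed flow $(\varphi^a_{-t})$ is isomorphic to $(\varphi_t^{a\circ\iota})$.

The action $a$ need not be ergodic and may have infinite entropy. For $\Lambda=\mathbb Z$ and $\iota(n)=-n$, the reduction respects both isomorphism and inversion.

**Corollary C.** Isomorphism of mixing zero-entropy diffeomorphisms of $\mathbb T^2$ is Borel bireducible with isomorphism of all invertible measure-preserving transformations of $\mathcal C$. It lies strictly above isomorphism of countable graphs. In particular, it is not classifiable by countable structures.

Thus the dimension in the isomorphism theorem of [GK2] drops from five to two, and its conclusion is strengthened to bireducibility with the full isomorphism problem. We make no real-analytic claim: our vector fields are flat at their zero.

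### Method

We first turn $a$ into a mixing flow $X(a)$ that remembers $a$ (§§2–4). We then recode $X(a)$ using the relative order of independent samples from the space of $a$ (§5). The recoded flow is a special flow over a rotation, with a controlled singularity (§6). This singularity can be turned into a smooth fixed point (§7).

Several ingredients adapt known ideas: random spacers [O, P], Rudolph's joining argument [R], matching by common subsequences [ORW], and stopping or slowing down near a point [Ko, Ka]. The coding by ergodic components in §8 is in the spirit of [H].

## 2. Combinatorial data

Fix $\Lambda$ and $\iota$. Write $[m]=\{1,\dots,m\}$ and $S=\bigcup_m\operatorname{Sym}(m)$.

If $\Lambda$ acts on $(Z,\nu)$, then $S\times\Lambda$ acts on $(\Omega,\nu^{\mathbb N})$, where $\Omega=Z^{\mathbb N}$. The group $\Lambda$ acts diagonally, and $S$ permutes coordinates by $(\sigma\omega)^{\sigma(i)}=\omega^i$. By the Hewitt–Savage law, $S$-invariant functions on $\Omega$ are constant almost everywhere.

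Enumerate $\Lambda=\{g_1=1,g_2,\dots\}$, allowing repetitions. Choose finite $\iota$-invariant sets $\Phi_s\ni1$ such that

$$|g\Phi_s\,\triangle\,\Phi_s|\le2^{-s}|\Phi_s|\qquad\text{for } g\in\{g_1,\dots,g_s\}\Phi_1\cdots\Phi_{s-1}.\tag{1}$$

One can take $\Phi_s=\Phi\cup\iota\Phi$ for a sufficiently invariant Følner set $\Phi\ni1$.

### Order types

Let $K=\mathcal C^\Lambda$, with the shift action. Fix an enumeration of its binary coordinates and order $K$ lexicographically. Write $z|l$ for the first $l$ bits of $z$.

Let $\mathcal M$ be the set of invariant probability measures on $K$ whose marginal at $1\in\Lambda$ is the fair-coin measure. The map $z\mapsto(a(g^{-1})z)_g$ identifies an action $a$ on $\mathcal C$ with the shift on $(K,\nu_a)$, where $\nu_a\in\mathcal M$ depends continuously on $a$.

Measures in $\mathcal M$ are nonatomic. Thus for almost every $\omega\in K^{\mathbb N}$ we can define the *order type* $o_m(\omega)\in\operatorname{Sym}(m)$. It sends $k$ to the index of the $k$th smallest of $\omega^1,\dots,\omega^m$. For $\sigma\in\operatorname{Sym}(m)$ we have $o_m(\sigma\omega)=\sigma o_m(\omega)$.

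**Lemma 1.** Given $m,s\geq 1$ and a finite $D\subset\Lambda$, there are $l\ge s$ and $M>m$ with the following property. For each $\nu\in\mathcal M$ there is a function on $\operatorname{Sym}(M)$, depending in a Borel way on $\nu$, such that outside a set of $\nu^{\mathbb N}$-measure at most $2^{-s}$:

1. its value at $o_M(\omega)$ is the array $((g\omega^i)|l)_{g\in D,\,i\le m}$;
2. for each $g\in D$, the $m$ words $(g\omega^i)|l$ are distinct.

*Proof.* Choose $l\geq s$ so that the first $l$ bits include $k$ bits of the identity coordinate, where $|D|m^2 2^{-k}\le2^{-s-1}$. By invariance, assertion 2 fails with probability at most $2^{-s-1}$.

Choose $l'$ so that $z|l'$ determines $(gz)|l$ for all $g\in D$. The function $U(z)=\nu\{z':z'\le z\}$ is uniformly distributed on $[0,1]$. Up to null sets, the cylinders of length $l'$ correspond under $U$ to $2^{l'}$ consecutive, possibly empty, intervals.

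Let $k_i$ be the rank of $\omega^i$ among $\omega^1,\dots,\omega^M$. Guess $\omega^i|l'$ by finding the interval that contains $k_i/M$. Given $\omega^i$, the variable $k_i-1$ is binomial with parameters $M-1$ and $U(\omega^i)$. Hence $\mathbb E|k_i/M-U(\omega^i)|^2\le1/M$.

A wrong guess requires either that $U(\omega^i)$ is within $\epsilon$ of an endpoint, or that $|k_i/M-U(\omega^i)|\ge\epsilon$. So some guess is wrong with probability at most
$$m\bigl(2^{l'+1}\epsilon+1/(M\epsilon^2)\bigr).$$
Choose $\epsilon$ and then $M$ to make this at most $2^{-s-1}$. ∎

Set $M_1=1$. Obtain $M_{s+1}$ from Lemma 1 with $m=M_s$ and $D=\Phi_1\cdots\Phi_s$. Put
$$n_0=0,\qquad n_s=\max\{n_{s-1}+1,\ M_{s+1}!\,|\Phi_s|\}.$$
For $n_{s-1}<n\le n_s$, let $m_n=M_s$ and $G_n=\operatorname{Sym}(m_n)$. Let $F_{n_s}=\Phi_s$, and let $F_n=\{1\}$ for all other $n$. Then $|G_{n+1}||F_n|\le n$.

For each $\nu\in\mathcal M$ we obtain maps $\pi_n:G_{n+1}\times F_n\to G_n$ and exceptional sets $\mathcal E_n$, of summable measure, such that

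$$o_{m_n}(g\omega)=\pi_n(o_{m_{n+1}}(\omega),g)\qquad(g\in F_n,\ \omega\notin\mathcal E_n).\tag{2}$$

For $n=n_s$ they come from Lemma 1. For other $n$, take $\pi_n(\sigma,1)=\sigma$ and $\mathcal E_n$ null. Only $\pi_n$ and $\mathcal E_n$ depend on $\nu$.

### Words

For a word $w$ over a group, $w\tau$ denotes the word obtained by multiplying each letter on the right by $\tau$.

**Lemma 2.** Let $G$ be a group of order at most $n$. There is a nonempty word $w$ over $G$, of length $2^{O(n^2)}$, whose translates $w\tau$, $\tau\in G$, have a common subsequence of length at least $(1-\frac1{2n^2})|w|$.

*Proof.* For two words of equal length, let $d$ be the proportion of letters of either word omitted from a longest common subsequence. Put $D(w)=\max_\tau d(w,w\tau)$ and $Q=4n^3$.

Form $w'$ by concatenating, over $g\in G$, the blocks
$$(wg)(wg^2)\cdots(wg^Q).$$
Compare $w'$ with $w'\tau$ block by block. Each block contributes distance at most $D(w)$, because $d(wg^k,wg^k\tau)=d(w,wg^k\tau g^{-k})$. The block with $g=\tau$ contributes at most $1/Q$, as one sees by shifting it by one subword. Therefore
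$$D(w')-1/Q\le(1-1/|G|)\,(D(w)-1/Q).$$

Start with one letter and iterate $n\lceil\log_2Q\rceil$ times. The resulting word has length $2^{O(n^2)}$ and satisfies $D(w)\le2/Q$. For each $\tau$, delete the positions of $w$ omitted from an optimal match with $w\tau$. The total proportion deleted is at most $2n/Q=1/(2n^2)$. ∎

Let $\Theta_n=\{k/n:k\in\mathbb Z,\ |k|\le n^2\}$.

**Lemma 3.** For a sufficiently large fixed integer $c$ and every $n\geq1$, there are an integer $r_n\in[2^{cn^2},2^{cn^2+1}]$ and sequences
$$\gamma_{n,j}=(\sigma_{n,j},g_{n,j})\in G_{n+1}\times F_n,\qquad\theta_{n,j}\in\Theta_n\qquad(j\in[r_n])$$
with the following properties.

- **(W1)** Every element of $G_{n+1}\times F_n$ occurs equally often.
- **(W2)** If $\bar j=r_n+1-j$, then $\gamma_{n,\bar j}=(\sigma_{n,j},\iota g_{n,j})$ and $\theta_{n,\bar j}=-\theta_{n,j}$.
- **(W3)** The words $((\sigma_{n,j}\tau,g_{n,j}))_j$, for $\tau\in G_{n+1}$, have a common subsequence $(\gamma^*_{n,i})_{i\in[R_n]}$ with $R_n\ge(1-\frac1{2n^2})r_n$.
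- **(W4)** For $k\ne0$ and letters $\gamma,\gamma'$, let $I$ be the set of $j$ with $j,j+k\in[r_n]$ and $(\gamma_{n,j},\gamma_{n,j+k})=(\gamma,\gamma')$. Then for all $\theta,\theta'\in\Theta_n$,
$$\Bigl|\#\{j\in I:(\theta_{n,j},\theta_{n,j+k})=(\theta,\theta')\}-|I|/|\Theta_n|^2\Bigr|\le r_n^{2/3}.$$

*Proof.* Take $w$ from Lemma 2 for $G_{n+1}$. Concatenate the words $((\sigma w_k,g))_k$ over $(\sigma,g)\in G_{n+1}\times F_n$. Append the reversal of the result, with $\iota$ applied to second coordinates. Repeat the whole word until its length lies in the required range. This gives (W1), (W3) and the first part of (W2).

Choose $\theta_{n,j}$ independently and uniformly for $j\le r_n/2$, and define the rest by (W2). For fixed $k\neq0$, the pair $(\theta_{n,j},\theta_{n,j+k})$ is uniform for all but at most one $j$. Changing one independent variable changes a count in (W4) by at most $4$. By McDiarmid's bounded differences inequality [M], each condition fails with probability at most
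$$2\exp\bigl(-(r_n^{2/3}-1)^2/(4r_n)\bigr).$$
There are at most $2r_nn^2|\Theta_n|^2$ conditions. For large $c$, the total failure probability is less than $1$ for every $n$. ∎

## 3. The flow associated to an action

Put $h_0=h_1=1$. For $n\ge1$, put
$$\ell_n=h_n+4h_{n-1}+2n,\qquad h_{n+1}=r_n\ell_n,\qquad p_{n,j}=(j-1)\ell_n+2h_{n-1}+n+\theta_{n,j}.$$
The interval $(p_{n,j},p_{n,j}+h_n)$ lies in $((j-1)\ell_n,j\ell_n)$, with a margin of at least $2h_{n-1}$ on each side. The products $\prod\ell_n/h_n$ and $\prod R_n/r_n$ have finite positive limits. Hence

$$h_n\asymp r_1\cdots r_{n-1}\asymp R_1\cdots R_{n-1},\qquad\log h_{n+1}\asymp n^3,\qquad\log(h_{n+1}/h_n)=O(n^2).\tag{3}$$

Let $a$ be an action on a standard probability space $(Z,\nu)$. Give $D_n=\prod_{k\ge n}[r_k]$ the uniform product measure. Let
$$X_n=\Omega\times D_n\times(0,h_n),$$
with the product measure divided by $r_1\cdots r_{n-1}$. Write its points as $(\omega_n,(j_k)_{k\ge n},u_n)$. Embed $X_n$ in $X_{n+1}$ by

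$$\omega_n=\gamma_{n,j_n}\omega_{n+1},\qquad u_{n+1}=u_n+p_{n,j_n}.\tag{4}$$

These embeddings preserve measure. The union $X(a)=\bigcup X_n$ has finite measure, which we normalize to a probability $\mu$.

The flow $\varphi_t$ adds $t$ to $u_n$ for all large $n$. The margins ensure that it is defined for all times. They also ensure that successive passages of an orbit through $X_n$ are separated by a time of at least $4h_{n-1}$.

A factor map $\psi:a\to a'$ induces a factor map $X(\psi):X(a)\to X(a')$, by applying $\psi$ to each coordinate of $\omega_n$. In particular, isomorphic actions give isomorphic flows.

A *test function* is a function equal to $b(\omega_m)\zeta(u_m)$ on some $X_m$ and zero elsewhere, with $b$ bounded Borel and $\zeta\in C_c^\infty(0,h_m)$. Call it *balanced* if $\int\zeta=0$.

**Lemma 4.** Test functions span a dense subspace of $L^2(\mu)$. Balanced test functions span a dense subspace of the functions of mean zero.

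*Proof.* The pair $(\omega_{n+1},u_{n+1})$ determines membership in $X_n$ and, on $X_n$, determines $(\omega_n,j_n,u_n)$. Thus the $\sigma$-algebras generated by $X_n$ and $(\omega_n,u_n)$ increase to the full $\sigma$-algebra. This proves the first assertion.

Suppose a function is orthogonal to all balanced test functions. Its conditional expectation on $X_n$, given $(\omega_n,u_n)$, then has the form $b_n(\omega_n)$. For $N>n$, the value $b_n(\omega)$ is the average of
$$b_N(\gamma_{N-1,j_{N-1}}^{-1}\cdots\gamma_{n,j_n}^{-1}\omega)$$
over the indices. By (W1), the permutation component of this product is uniform on $G_N$ and independent of the $\Lambda$ component. So $b_n$ is $G_N$-invariant for every $N$, and is therefore constant. The constants agree, so the original function is constant. ∎

A test function $\xi$ has the form $\xi_n(\omega_n,u_n)$ on $X_n$ for all large $n$. Extend $\xi_n(\omega,\cdot)$ by zero to $\mathbb R$. For a balanced test function $\xi$ on $X(a)$ and a test function $\eta$ on $X(a')$, define
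$$C_n(\omega,\omega',t)=\frac1{h_n}\int\xi_n(\omega,u)\,\eta_n(\omega',u+t)\,du.$$
These functions are uniformly bounded, and $C_n$ vanishes for $|t|\ge h_n$.

**Lemma 5.** Both $C_{n+1}$ and $C_{n+2}$ tend to zero as $n\to\infty$, uniformly in $\omega,\omega'$ and $|t|\ge h_n$.

*Proof.* By (4),
$$C_{n+1}(\omega,\omega',t)=\frac{h_n}{h_{n+1}}\sum_k\ \sum_{j:\ j,j+k\in[r_n]}C_n\bigl(\gamma_{n,j}\omega,\ \gamma_{n,j+k}\omega',\ t-k\ell_n+\theta_{n,j}-\theta_{n,j+k}\bigr).$$
We show that the terms with $k\ne0$ contribute $o(1)$, uniformly in all three variables.

For a given $t$, at most two values of $k$ contribute. Fix one, with $k\ne0$. Replace $(\theta_{n,j},\theta_{n,j+k})$ in each term by an average over $\Theta_n^2$. By (W4), this changes the normalized sum by $O(n^2|\Theta_n|^2r_n^{-1/3})=o(1)$.

Each $\xi_n(\omega,\cdot)$ is a sum of disjointly supported translates of bounded multiples of $\zeta$, and $\int\zeta=0$. So these functions are uniformly Lipschitz and have uniformly bounded primitives. It follows that
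$$\frac1{|\Theta_n|}\sum_{\theta\in\Theta_n}\xi_n(\omega,u-\theta)=O(1/n)$$
uniformly. Each averaged term is therefore $O(1/n)$, which proves the claim.

For $|t|\ge h_n$ the terms with $k=0$ vanish, so $C_{n+1}=o(1)$. In the same expansion for $C_{n+2}$, the terms with $k=0$ are values of $C_{n+1}$ at $t$. Hence $C_{n+2}=o(1)$ too. ∎

**Proposition 6.** The flow $X(a)$ is mixing. Its time reversal is isomorphic to $X(a\circ\iota)$.

*Proof.* Take $a'=a$ and $h_n\le|t|<h_{n+1}$. An orbit cannot leave $X_{n+2}$ and return within time $|t|$. Thus
$$\int\xi\cdot(\eta\circ\varphi_t)\,d\mu=\mu(X_{n+2})\int C_{n+2}(\omega,\omega,t)\,d\nu^{\mathbb N}(\omega).$$
Lemmas 4 and 5 give mixing.

By (W2), $p_{n,j}+p_{n,\bar j}+h_n=h_{n+1}$. Together with the first part of (W2), this shows that the maps
$$(\omega_n,(j_k),u_n)\mapsto(\omega_n,(\bar j_k),h_n-u_n)$$
from $X_n(a)$ to $X_n(a\circ\iota)$ are compatible with (4). They define an isomorphism that reverses time. ∎

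## 4. The flow remembers the action

**Proposition 7.** Fix $t>0$. Every measure-preserving map $\Psi:X(a)\to X(a')$ with $\Psi\varphi_t=\varphi_t\Psi$ equals $\varphi_d\circ X(\psi)$, for a unique $d\in\mathbb R$ and a unique factor map $\psi:a\to a'$.

*Proof.*

**Step 1: synchronization.** For large $n$, put $d_n(x)=u_n(\Psi x)-u_n(x)$. We claim that, almost surely, $|d_{n+1}|<h_n$ for all large $n$.

Let $\lambda_\Psi$ be the graph joining of $\Psi$, and put
$$\bar\lambda=\frac1t\int_0^t(\varphi_s\times\varphi_s)_*\lambda_\Psi\,ds.$$
Take $\xi,\eta$ as in Lemma 5. Since $\varphi_t$ is ergodic, the averages of $\xi(\varphi_sx)\eta(\varphi_s\Psi x)$ over long intervals containing $s=0$ converge almost surely to $\int\xi\otimes\eta\,d\bar\lambda$.

Suppose $|d_{n+1}(x)|\ge h_n$, and average over the current passage of $x$ through $X_{n+1}$. During this time, the orbit of $\Psi x$ meets at most two passages through $X_{n+1}(a')$. Each contributes a value of $C_{n+1}$. For the current passage of $\Psi x$, the time argument is $d_{n+1}$. For any other passage, it differs from $d_{n+1}$ by at least $h_{n+1}+4h_n$. Since $|d_{n+1}|<h_{n+1}$, both arguments have modulus at least $h_n$. By Lemma 5, the average is $o(1)$.

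If this happened infinitely often on a set of positive measure, all the integrals $\int\xi\otimes\eta\,d\bar\lambda$ would vanish. Lemma 4 would give $\bar\lambda=\mu\times\mu'$. By mixing, this measure is ergodic for $\varphi_t\times\varphi_t$. It would therefore equal almost every one of the invariant measures whose average defines $\bar\lambda$. This is impossible, because those measures are carried by graphs and $\mu'$ is nonatomic. The claim follows.

Let $j_n,j_n'$ be the indices of $x,\Psi x$. For large $n$,
$$|p_{n,j_n'}-p_{n,j_n}|=|d_{n+1}-d_n|<h_n+h_{n-1}.$$
Distinct positions differ by at least $h_n+4h_{n-1}$. So $j_n=j_n'$, and $d_n$ is eventually constant in $n$. Its limit is $\varphi_t$-invariant, hence almost surely a constant $d$.

Replace $\Psi$ by $\varphi_{-d}\Psi$. It now preserves $u_n$ for all large $n$. Since $u_{n+1}$ determines membership in $X_n$ and the values $j_n,u_n$, on each $X_n$ we have
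$$\Psi(\omega,\mathbf j,u)=(\Psi_{n,\mathbf j,u}(\omega),\mathbf j,u).$$

**Step 2: the fibre map is constant.** Let $\lambda_{n,\mathbf j,u}$ be the graph measure of $\Psi_{n,\mathbf j,u}$ on $\Omega\times\Omega'$. It is $t$-periodic in $u\in(0,h_n)$. With $S\times\Lambda$ acting diagonally, almost everywhere

$$\lambda_{n,(j,\mathbf j),u}=\gamma_{n,j}\,\lambda_{n+1,\mathbf j,u+p_{n,j}}.\tag{5}$$

Consider only $n$ with $h_n>t$. For $\kappa\in(2\pi/t)\mathbb Z$, define complex measures of norm at most $1$ by
$$\hat\lambda_n(\kappa)=\frac1t\int_0^t\!\int_{D_n}e^{-i\kappa u}\lambda_{n,\mathbf j,u}\,d\mathbf j\,du.$$
Then

$$\hat\lambda_n(\kappa)=\frac1{r_n}\sum_je^{i\kappa p_{n,j}}\,\gamma_{n,j}\hat\lambda_{n+1}(\kappa).\tag{6}$$

Fix $\kappa\ne0$. The average $\epsilon_n$ of $e^{i\kappa\theta}$ over $\Theta_n$ tends to zero. Each letter $\gamma$ occurs $N_\gamma\ge r_n/n$ times. Expanding the square and applying (W4) to each nonzero difference of indices gives
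$$\Bigl|\sum_{j:\gamma_{n,j}=\gamma}e^{i\kappa p_{n,j}}\Bigr|^2\le r_n+|\epsilon_n|^2N_\gamma^2+2|\Theta_n|^2r_n^{5/3}=o(N_\gamma^2).$$
So $\|\hat\lambda_n(\kappa)\|\to0$. By (6) these norms are nondecreasing in $n$, so they all vanish.

Consequently $\lambda_n=\int\lambda_{n,\mathbf j,u}\,d\mathbf j$ does not depend on $u$, outside a null set. By (W1), it is the uniform average of $\gamma\lambda_{n+1}$ over $\gamma\in G_{n+1}\times F_n$.

Iterate this identity through stage $n_s$, for large $s$. The permutation averages combine to the uniform average over $\operatorname{Sym}(M_{s+1})$, so $\lambda_n$ is $S$-invariant. The $\Lambda$ averages combine to a convex combination of uniform averages over sets $g\Phi_s$ with $g\in\Phi_1\cdots\Phi_{s-1}$. By (1), $\|g_i\lambda_n-\lambda_n\|\le2^{1-s}$ for $i\le s$. Hence every $\lambda_n$ is $(S\times\Lambda)$-invariant, and they all equal one measure $\lambda$.

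By (5), the conditional mean of $\lambda_{n,\mathbf j,u}$ given any initial segment of $\mathbf j$ is $\lambda$. Martingale convergence gives $\lambda_{n,\mathbf j,u}=\lambda$ almost everywhere. Thus almost all fibre maps equal a single measure-preserving, $(S\times\Lambda)$-equivariant map $\Psi_\infty:\Omega\to\Omega'$.

**Step 3: the fibre map acts coordinatewise.** The first coordinate of $\Psi_\infty(\omega)$ is invariant under all finite permutations fixing $1$. Apply the Hewitt–Savage law conditionally on $\omega^1$. It shows that this coordinate equals $\psi(\omega^1)$ for some measurable $\psi$. By $S$-equivariance, the $i$th coordinate is $\psi(\omega^i)$. The map $\psi$ preserves measure and is $\Lambda$-equivariant.

Finally, $d$ and $\psi$ can be read off from the coordinates $u_n$ and $\omega_n$, so they are unique. ∎

If $\Psi$ is invertible, applying the proposition to $\Psi^{-1}$ shows that $\psi$ is invertible.

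## 5. Recoding by finite labels

For $\tau\in G_{n+1}$, use (W3) to choose a permutation $J_{n,\tau}$ of $[r_n]$, increasing on $[R_n]$, such that

$$(\sigma_{n,j}\tau,g_{n,j})=\gamma^*_{n,i}\qquad\text{when } i\le R_n\text{ and }j=J_{n,\tau}(i).\tag{7}$$

A *labelling* $L$ is any sequence of maps $L_n:[R_n]\to G_n$. Given $L$, put
$$P_n(i,i')=p_{n,J_{n,\tau}(i)},\qquad\text{where }\tau=L_{n+1}(i').$$
The margins give

$$P_n(1,i')\ge2h_{n-1},\qquad P_n(i,i')-P_n(i-1,i')\ge h_n+4h_{n-1},\qquad P_n(R_n,i')+h_n\le h_{n+1}.\tag{8}$$

Let $W_n=\prod_{k\ge n}[R_k]\times(0,h_n)$. Embed it in $W_{n+1}$ by dropping $i_n$ and setting
$$u_{n+1}=u_n+P_n(i_n,i_{n+1}).$$
As in §3, $W(L)=\bigcup W_n$ carries a flow and an invariant probability $\mu_W$. On $W_n$, this measure is a constant independent of $n$ times the product measure divided by $R_1\cdots R_{n-1}$.

**Proposition 8.** Let $a$ be the shift on $(K,\nu)$, with $\nu\in\mathcal M$. Put $L_n(i)=\pi_n(\gamma^*_{n,i})$. Then $X(a)\cong W(L)$.

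*Proof.* On $X_n$, for $k\ge n$, define
$$\tau_k=o_{m_k}(\omega_k),\qquad i_k=J_{k,\tau_{k+1}}^{-1}(j_k),\qquad\tilde\omega_k=\sigma_{k,j_k}\omega_{k+1}.$$
For the normalized measure on $X_n$, the variables $u_n,j_n,\dots,j_{N-1},\omega_N$ are independent for each $N>n$. Moreover $\tau_{k+1}$ is determined by $\omega_N$ and $j_{k+1},\dots,j_{N-1}$. It follows that the $i_k$ are independent, uniform on $[r_k]$, and independent of $u_n$. Also, $\tilde\omega_k$ has law $\nu^{\mathbb N}$.

By Borel–Cantelli, almost every point satisfies

$$i_k\le R_k\quad\text{and}\quad\tilde\omega_k\notin\mathcal E_k\tag{9}$$

for all large $k$. For such $k$, equation (7) gives $(o_{m_{k+1}}(\tilde\omega_k),g_{k,j_k})=\gamma^*_{k,i_k}$. Since $\omega_k=g_{k,j_k}\tilde\omega_k$, equation (2) gives $\tau_k=L_k(i_k)$. Thus $p_{k,j_k}=P_k(i_k,i_{k+1})$ for all large $k$. Therefore
$$\Xi(x)=((i_k)_{k\ge n},u_n)\qquad(n\text{ large})$$
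is a well-defined equivariant map to $W(L)$.

*It preserves measure.* Restrict $\mu$ to the points of $X_n$ with $i_k\le R_k$ for all $k\ge n$. By independence, the coordinates $((i_k),u_n)$ send this measure to $c'\mu_W|_{W_n}$, with $c'$ independent of $n$. Letting $n\to\infty$ shows that $c'\le1$. Now restrict further to the points satisfying (9) for all $k\ge n$. These sets increase to a conull set, so $\Xi_*\mu\le c'\mu_W$. Since $\Xi_*\mu$ and $\mu_W$ are probabilities, they are equal.

*It is injective on a conull set.* For all large $n$, the point $\Xi(x)$ determines $u_n$ and the $i_k$ with $k\geq n$. Hence it determines the $\tau_k$ and the $j_k$. Take $k=n_s\ge n$. Then
$$\omega_n=\sigma g\,\tilde\omega_k$$
for known elements $\sigma\in\operatorname{Sym}(M_s)$ and $g\in\Phi_1\cdots\Phi_s$. The order type $o_{M_{s+1}}(\tilde\omega_k)$ is also known. By (9) and Lemma 1, it determines the first $s$ bits of the first $M_s$ coordinates of $\omega_n$. Letting $s\to\infty$ recovers $\omega_n$.

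An injective measure-preserving map between standard probability spaces is an isomorphism. ∎

## 6. A special flow over a rotation

In §§6 and 7, all constants are independent of the labelling $L$.

### The rotation

Let $\alpha=[0;1,R_1,R_2,\dots]$. Put $q_0=q_1=1$, $\delta_0=\alpha$, $\delta_1=\alpha-1$, and
$$q_{n+1}=R_nq_n+q_{n-1},\qquad\delta_{n+1}=R_n\delta_n+\delta_{n-1}.$$
Then $\delta_n\equiv q_n\alpha\pmod1$, the signs of $\delta_n$ alternate, and
$$\beta_n:=|\delta_n|\asymp1/q_{n+1}\asymp1/h_{n+1}.$$

Let $B_n$ be the open interval between $0$ and $\delta_{n-1}$. The standard two-tower partition for a rotation says that the intervals

$$B_n+k\alpha\quad(0\le k<q_n),\qquad B_{n+1}+k\alpha\quad(0\le k<q_{n-1})\tag{10}$$

partition $\mathbb T$, up to endpoints.

For $x\in B_{n+1}$ and $i\in[R_n]$, write
$$x[i]=x+\delta_{n-1}+(i-1)\delta_n.$$
This is the iterate of $x$ at time $q_{n-1}+(i-1)q_n$. The intervals $I_{n,i}=\{x[i]:x\in B_{n+1}\}$ are the *cells of level $n$*. They tile $B_n\setminus B_{n+2}$. Together, the cells of all levels form a locally finite tiling of $\mathbb T\setminus\{0\}$. Writing $|x|$ for the distance to $0$, we have $\beta_{n+1}\le|x|\le\beta_{n-1}$ on cells of level $n$.

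### A background roof

Use coordinates $(x,y)\mapsto(x+\alpha y,y)$ on $\mathbb T^2$, with $|x|,|y|\le\frac12$. The vector field $\partial_y$ generates the linear flow in direction $(\alpha,1)$. Its return map to the circle $y=-\frac12$ is rotation by $\alpha$.

Put $r=\sqrt{x^2+y^2}$. Fix an explicit positive smooth function on $\mathbb T^2\setminus\{0\}$ that equals $r^{-2}\exp(-(\log\frac1r)^{3/4})$ for $r\le\frac14$ and equals $1$ for $r\ge\frac13$. Let $\rho_0$ be this function times a small rational $c_0>0$. Set
$$f_0(x)=\int_{-1/2}^{1/2}\rho_0(x,y)\,dy.$$

By subadditivity of $s\mapsto s^{3/4}$,
$$\exp\bigl(-(\log\tfrac1r)^{3/4}\bigr)\le C(r/|x|)^{1/2}\exp\bigl(-(\log\tfrac1{|x|})^{3/4}\bigr).$$
Also $|\partial_x^k\rho_0|\le C_kr^{-k}\rho_0$. Integration in $y$ gives
$$|f_0^{(k)}(x)|\le C_kc_0|x|^{-1-k}\exp\bigl(-(\log\tfrac1{|x|})^{3/4}\bigr).$$
On cells of level $n$, (3) gives $(\log\frac1{|x|})^{3/4}\asymp n^{9/4}$, whereas $|x|^{-1}/h_{n-1}\leq e^{O(n^2)}$. We can therefore choose $c_0$ so that, on every cell of level $n$,

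$$0<f_0\le h_{n-1},\qquad|f_0^{(k)}|\le C_kh_{n-1}\beta_{n+1}^{-k}.\tag{11}$$

### Adjusting the roof

Put $w_n=2^{-n}\beta_n$. Choose explicit smooth cutoffs $0\le\chi_n\le1$, compactly supported in the union of the cells of level $n$. Require that $\chi_n=1$ on all but a proportion $2^{-n}$ of each such cell, and that $|\chi_n^{(k)}|\le C_kw_n^{-k}$.

We construct $f=f_0+f_1$ one level at a time. Write $A_0=0$ and
$$A_n(x)=\sum_{0<k<q_n}f(x+k\alpha)\qquad(x\in B_n).$$
Thus $A_1=0$. By (10), $A_n$ involves only cells of level less than $n$. Splitting the orbit of $x\in B_{n+1}$ gives

$$A_{n+1}(x)=A_{n-1}(x)+\sum_{i=1}^{R_n}\bigl(f(x[i])+A_n(x[i])\bigr).\tag{12}$$

For $x\in I_{n+1,i'}$, abbreviate $P(i)=P_n(i,i')$ and define
$$\begin{aligned}f_1(x[1])&=\chi_{n+1}(x)\bigl(P(1)-A_{n-1}(x)-f_0(x[1])\bigr),\\ f_1(x[i])&=\chi_{n+1}(x)\bigl(P(i)-P(i-1)-A_n(x[i-1])-f_0(x[i])\bigr)\qquad(i\ge2).\end{aligned}\tag{13}$$
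Set $f_1=0$ at the remaining points of the closed cells of level $n$. The cutoffs make $f_1$ smooth on $\mathbb T\setminus\{0\}$.

**Lemma 9.** We have $f_1\ge0$ and $A_n\le h_n$. The integral of $f$ over the union of the cells of level $n$ is $O(n^{-2})$. For every $k\geq0$,

$$|x|^{k+1}|f_1^{(k)}(x)|\le C_k\exp\bigl(C_k(\log\tfrac1{|x|})^{2/3}\bigr).\tag{14}$$

*Proof.* Suppose $A_{n-1}\le h_{n-1}$ and $A_n\le h_n$. Then (8) and (11) show that the expressions in (13) are nonnegative. Substituting them in (12) gives

$$A_{n+1}=\chi_{n+1}\bigl(P(R_n)+A_n(x[R_n])\bigr)+(1-\chi_{n+1})\Bigl(A_{n-1}+\sum_i\bigl(f_0(x[i])+A_n(x[i])\bigr)\Bigr).\tag{15}$$

This is a convex combination of two quantities in $[0,h_{n+1}]$. The first assertions follow by induction.

For $n\geq2$, wherever $\chi_n=1$, equation (15) gives
$$A_n\ge(R_{n-1}-1)\ell_{n-1}=(1-O(n^{-2}))h_n.$$
Integrate (12) over $B_{n+1}$. The integral of $f$ over level $n$ is then at most
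$$\beta_n\bigl(h_{n+1}-(1-O(n^{-2}))R_nh_n\bigr)=O(n^{-2}).$$

Fix $k\geq1$ and put $N_n=\max_{1\le l\le k}w_n^l\sup|A_n^{(l)}|/h_n$, with $N_0=N_1=0$. By (11), derivatives of order $1\le l\le k$ of the two quantities combined in (15) are bounded by
$$h_{n+1}\bigl(\max(N_n,N_{n-1})w_n^{-l}+C_kw_{n+1}^{-l}\bigr).$$
Leibniz's rule yields
$$N_{n+1}\le C_k\Bigl(1+\frac{w_{n+1}}{w_n}\max(N_n,N_{n-1})\Bigr).$$
Since $w_{n+1}/w_n\to0$, the sequence $N_n$ is bounded.

Now (13) gives $|f_1^{(k)}|\le C_kh_{n+1}w_{n+1}^{-k}$ on level $n$, for every $k\geq0$. There $|x|\le\beta_{n-1}$, so the left side of (14) is at most $e^{O_k(n^2)}$. Since $\log(1/|x|)\asymp n^3$, this proves (14). ∎

Let $Y(L)$ be the special flow over rotation by $\alpha$ under the integrable roof $f$.

**Proposition 10.** If $W(L)$ is ergodic, then $Y(L)\cong W(L)$.

*Proof.* Let $Y_n$ consist of the points reached from $(x_n+\alpha,0)$ in time $u_n$, where $x_n\in B_n$ and $0<u_n<A_n(x_n)$. The unnormalized invariant measure on $Y_n$ is $dx_n\,du_n$.

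By (10), the complement of $Y_n$ has two parts, up to a null set. One lies over the shrinking set $B_n\cup B_{n+1}$. The other has measure at most $\beta_nh_{n-1}$, which is summable. Within $Y_n$, the set where $\chi_n(x_n)\ne1$ has measure at most $(2^{-n}\beta_{n-1}+\beta_{n+1})h_n$, which is also summable.

Thus almost every point lies in $Y_n$, with $\chi_n(x_n)=1$, for all large $n$. Define $i_n$ by $x_n\in I_{n,i_n}$. Then $x_n=x_{n+1}[i_n]$, and (13) telescopes to
$$u_{n+1}-u_n=A_{n-1}(x_{n+1})+\sum_{i\le i_n}f(x_{n+1}[i])+\sum_{i<i_n}A_n(x_{n+1}[i])=P_n(i_n,i_{n+1}).$$
So $((i_k)_{k\ge n},u_n)$ defines a map to $W(L)$. It is equivariant, because almost every bounded orbit segment lies in a single passage through $Y_n$ for all large $n$.

Prescribing $i_n,\dots,i_{N-1}$ confines $x_n$ to an interval of length $\beta_{N-1}\le C/(R_1\cdots R_{N-1})$. Hence the map is injective, and its image measure is absolutely continuous with respect to $\mu_W$. After normalization, this invariant measure equals $\mu_W$ by ergodicity. ∎

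## 7. Smoothing the singularity

**Proposition 11.** For every labelling $L$, the flow $Y(L)$ is isomorphic to the flow of a smooth divergence-free vector field $V_L$ on $\mathbb T^2$ with exactly one zero.

*Proof.*

**Step 1: a singular density.** Take an explicit smooth $\zeta\ge0$, supported in $(-1,1)$, with integral $1$. Put $b(x)=\frac14|\sin\pi x|$ and
$$\rho(x,y)=\rho_0(x,y)+\frac{f_1(x)}{b(x)}\,\zeta\Bigl(\frac y{b(x)}\Bigr).$$
The second term is supported where $|y|\le b(x)$, and there $|x|\asymp r$. So $\rho$ is positive and smooth on the punctured torus, and $\int\rho\,dy=f(x)$. The field $\rho^{-1}\partial_y$ preserves the finite measure $\rho\,dx\,dy$. Its flow is isomorphic to $Y(L)$.

**Step 2: a new chart at the puncture.** In polar coordinates, for $r\le\frac14$, put $\bar\rho(r)=\int_0^{2\pi}\rho(r,\vartheta)\,d\vartheta$ and
$$\hat r^2=\epsilon^2\int_0^r\bar\rho(s)s\,ds,\qquad\hat\vartheta=\frac{2\pi}{\bar\rho(r)}\int_0^\vartheta\rho(r,\vartheta')\,d\vartheta'.$$
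Choose a rational $\epsilon>0$ so that $\hat r(\frac14)<\frac18$ for all $L$. This is possible by Lemma 9. With $(\hat x,\hat y)=(\hat r\cos\hat\vartheta,\hat r\sin\hat\vartheta)$, direct calculation gives

$$d\hat x\wedge d\hat y=\pi\epsilon^2\rho\,dx\wedge dy.\tag{16}$$

**Step 3: the field is flat in this chart.** Put $v=\log(1/r)$. Call a smooth function of $(v,\vartheta)$, for $v\geq\log 8$, *slow* if each derivative, including that of order zero, is $O(e^{Cv^{3/4}})$. The constant $C$ may depend on the derivative.

Slow functions form an algebra closed under differentiation. If a slow function is bounded below by $e^{-Cv^{3/4}}$, then its reciprocal and square root are slow.

We have $\partial_v=-x\partial_x-y\partial_y$ and $\partial_\vartheta=x\partial_y-y\partial_x$. So (14) shows that $r^2\rho$ is slow. It is at least $c_0e^{-v^{3/4}}$. Therefore $(r^2\rho)^{-1}$, $r^2\bar\rho$, $\cos\hat\vartheta$ and $\sin\hat\vartheta$ are slow.

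The function $\hat r^2$ is bounded, and its $v$-derivative is the slow function $-\epsilon^2r^2\bar\rho$. Integrating over $[v,v+1]$ gives $\hat r^2\ge c''e^{-v^{3/4}}$ with $c''>0$. Thus $\hat x$ and $\hat y$ are slow.

By (16), their Jacobian with respect to $(v,\vartheta)$ is $-\pi\epsilon^2r^2\rho$. It follows that $\partial_{\hat x}$ and $\partial_{\hat y}$ are combinations of $\partial_v$ and $\partial_\vartheta$ with slow coefficients. On the other hand,
$$\rho^{-1}\partial_y=e^{-v}(r^2\rho)^{-1}(-\sin\vartheta\,\partial_v+\cos\vartheta\,\partial_\vartheta).$$
So the components of the field in the new chart, and all their $(\hat x,\hat y)$-derivatives, are $e^{-v}$ times slow functions. By the lower bound on $\hat r$, each is $O(\hat r^N)$ for every $N$. The field therefore extends smoothly by zero at the origin.

**Step 4: global coordinates.** On $\frac18\le r\le\frac14$, interpolate convexly from $(\hat r,\hat\vartheta)$ to $(r,\vartheta)$, using a nondecreasing cutoff in $r$. The radial coordinate still has positive derivative, since $\hat r<r$ there. The angular coordinate still has positive $\vartheta$-derivative.

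Extend by the identity. This gives a homeomorphism $H$ of $\mathbb T^2$ that is a diffeomorphism off $0$. The transported field is smooth and has one zero. By (16), the transported measure has a smooth positive density, which is constant near $0$. Normalize this density to a probability density $\varpi$.

In the standard coordinates of the torus, put $\bar\varpi(s)=\int_0^1\varpi(s,t)\,dt$. The triangular map
$$(s,t)\mapsto\Bigl(\int_0^s\bar\varpi,\ \ \frac1{\bar\varpi(s)}\int_0^t\varpi(s,t')\,dt'\Bigr)\tag{17}$$
is a smooth diffeomorphism of $\mathbb T^2$ taking this measure to Lebesgue measure. Transporting the field once more gives $V_L$. ∎

**Lemma 12.** The map $L\mapsto V_L$ is continuous for the product and $C^\infty$ topologies. The field $V_L$ and its time-one map are uniformly primitive recursive relative to $L$ and the fixed combinatorial data.

*Proof.* All the estimates above are uniform in $L$. Their dependence on the order of differentiation comes from explicit cutoffs, the product and chain rules, and the recursion for $N_n$. The constants therefore have primitive recursive bounds.

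Fix an order of differentiation and an accuracy. Step 3 gives an explicit disc in the new chart on which the field can be replaced by zero to that accuracy. By Lemma 9, the $\rho$-mass of the strip $|x|<\beta_n$ is $O(1/n)$. This yields an explicit $r_*>0$ such that the complement of the disc corresponds to a subset of $\{r\ge r_*\}$.

On $\{r\ge r_*\}$, the density $\rho$ involves only an explicitly bounded number of levels. It is given by finitely many labels, the number $\alpha$, explicit smooth functions, and integrals over compact intervals. The number $\alpha$ is computed from its continued fraction. The one improper integral, which defines $\hat r$, can be truncated using the same $O(1/n)$ bound.

On the regions concerned, $H$ and (17) are triangular, and their diagonal derivatives have explicit positive lower bounds. They can be inverted to any accuracy by a bounded grid search.

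This computes the derivatives of $V_L$, uniformly on $\mathbb T^2$, with primitive recursive bounds on the work and on the number of labels consulted. Continuity follows. Finally, Euler's method for the flow and its variational equations, with Grönwall's error bounds, computes the time-one map and all its derivatives. ∎

**Proof of Theorem B.** Let $L(a)$ be the labelling of Proposition 8 for $\nu_a$. It is Borel in $a$ by Lemma 1. Thus $V_a=V_{L(a)}$ is Borel in $a$ by Lemma 12.

By Propositions 6 and 8, $W(L(a))$ is ergodic. Propositions 8, 10 and 11 then give
$$\varphi^a\cong Y(L(a))\cong W(L(a))\cong X(a).$$
Mixing and assertion 3 follow from Proposition 6. Assertion 2 follows from Proposition 7. The entropy is zero by Abramov's formula, since $Y(L(a))$ is a special flow over a rotation. ∎

## 8. Graphs and sentences

Let $\Lambda$ be the countable abelian group of continuous functions $g:\mathcal C\times\mathcal C\to\mathbb Z/2$. Let $\iota$ exchange the two variables.

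Call a directed graph $E\subset\mathbb N^2$, with loops allowed, *padded* if it has infinitely many isolated vertices. Write $E^{\rm op}$ for the graph with all arrows reversed.

Give $\mathcal C^{\mathbb N}\times(\mathbb Z/2)^E$ the fair-coin measure. Define an action $a_E$ on it by
$$g\cdot\bigl(y,(z_{uv})\bigr)=\bigl(y,(z_{uv}+g(y_u,y_v))\bigr).$$
We identify this space with $\mathcal C$ by interleaving the bits of $y$ with the bits $z_{uv}$, skipping pairs not in $E$.

**Lemma 13.** For padded graphs, $a_E\cong a_{E'}$ if and only if $E$ and $E'$ are isomorphic. Moreover, $a_E\circ\iota\cong a_{E^{\rm op}}$.

*Proof.* Relabelling coordinates proves the "if" direction and the last assertion.

For almost every $y$, the coordinates $y_u$ are distinct. Evaluations at distinct points of $\mathcal C^2$ are linearly independent homomorphisms $\Lambda\to\mathbb Z/2$. So $\Lambda$ acts on the fibre over $y$ by a dense group of translations, and this fibre is an ergodic component.

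Its eigenvalue group is the span of the evaluations at the points of
$$E(y)=\{(y_u,y_v):(u,v)\in E\}.$$
By linear independence, this span determines $E(y)$.

An isomorphism of actions matches almost all ergodic components. Hence $E(y)=E'(y')$ for some injective sequences $y,y'$. This identifies the non-isolated parts of the two graphs. Padding extends the identification to an isomorphism. ∎

**Proof of Corollary C.** Theorem B for $\mathbb Z$ gives one reduction. Regarding a diffeomorphism as a measure-preserving transformation gives the other.

Given a countable simple graph, put a loop at every vertex and then pad it. Lemma 13 and Theorem B now reduce graph isomorphism to the smooth relation. A reduction in the opposite direction would classify all measure-preserving transformations by countable structures, which is impossible by [H, FW1]. ∎

**Proof of Theorem A.** We use the $\Sigma^1_1$-completeness of isomorphism for computable graphs (see [GoK, FF]), in the following form. For every $\Sigma^1_1$ set $A\subset\mathbb N$, there are uniformly computable simple undirected graphs $\mathsf P_N,\mathsf Q_N$ on $\mathbb N$ that are isomorphic exactly when $N\in A$. Apply this to the set of codes of true $\Sigma^1_1$ sentences.

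Take the disjoint union of $\mathsf P_N$ and $\mathsf Q_N$, regarding each edge as a pair of opposite arrows. Add an arrow from every vertex of $\mathsf P_N$ to every vertex of $\mathsf Q_N$. The one-way arrows distinguish the two parts. So the resulting directed graph is isomorphic to its opposite exactly when $\mathsf P_N$ and $\mathsf Q_N$ are isomorphic.

Modify this graph as follows.

1. Replace each arrow $u\to v$ by a path $u\to(u,v,s)\to v$. Here $s$ is the exact number of steps taken by the algorithm that verifies the arrow.
2. Put a loop at each original vertex.
3. Add a disjoint directed cycle of length $N+3$.
4. Leave all unused triples isolated.

The resulting padded graph $E_N$ is primitive recursive, uniformly in $N$. The original graph can be recovered from the looped vertices and the subdivided arrows, and the construction respects reversal. Hence $E_N$ is isomorphic to $E_N^{\rm op}$ exactly when sentence $N$ is true. The added cycle is the only component with edges but no loops. So for $M\ne N$, the graph $E_M$ is isomorphic to neither $E_N$ nor $E_N^{\rm op}$.

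Let $T_N$ be the time-one map of $V_{a_{E_N}}$. Theorem B and Lemma 13 give assertions 1–3.

It remains to check effectivity. Take $\Phi_s$ to be the finite subgroup of functions depending only on the first $s$ bits of each variable, and enumerate $\Lambda$ so that $g_s\in\Phi_s$. The choices in Lemmas 1 and 2 are explicit. Those in Lemma 3 and (7) are bounded searches.

Each bit of $a_{E_N}(g)z$ is an explicit function of finitely many bits of $z$. Thus the cylinder probabilities of $\nu_{a_{E_N}}$ are dyadic rationals, computed primitive recursively. By the proof of Lemma 1, the labels are primitive recursive uniformly in $N$. Lemma 12 now gives one primitive recursive program for the whole family $T_N$. Substituting $N$ into it gives the required code. ∎

**Optimality.** For a computable diffeomorphism $T$, the assertion $T\cong T^{-1}$ is itself $\Sigma^1_1$. Indeed, it says that there is a rapidly converging sequence of permutations of dyadic squares whose limit, in the group of measure-preserving transformations, conjugates $T$ to $T^{-1}$. The conditions on the sequence are arithmetical. Since $\Pi^1_1$ truth is not $\Sigma^1_1$, Theorem A cannot be extended to $\Pi^1_1$ sentences.

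**Independence.** The proof is carried out in ZFC. Apply Theorem A to $\mathrm{Con}(\mathrm{ZFC})$. If ZFC is consistent, we obtain a primitive recursive mixing diffeomorphism of $\mathbb T^2$ that is isomorphic to its inverse, although ZFC does not prove this.
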